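\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\cB{\mathcal B}
\def\cK{\mathcal K}
\def\cA{\mathcal A}
\def\al{\alpha}
\def\la{\lambda}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{cor}{Corollary}

\title{Multifractal analysis of the size of Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(\al)$ be the radius of the maximal linearization domain of a holomorphic map at an elliptic fixed point with frequency $\al\in\R^d$. When $d=1$, the Brjuno function is an arithmetic model of $L=-\log r$, and Jaffard and Martin showed that this model is multifractal. We analyse $L$ itself, in every dimension, using the exponential endpoint of the Calder\'on--Zygmund exponents. For every analytic family of rational maps, and for conservative H\'enon families of any degree in $\C^d$, the set where the exponent of $L$ equals $H\in[0,1/(d+1)]$ has Hausdorff dimension $d-1+(d+1)H$, and the exponent is $1/(d+1)$ almost everywhere. We also prove that $L$ is H\"older continuous on Diophantine classes, and that it belongs to $W^{s,d+1}_{loc}$ for $s<1/(d+1)$, a threshold which is optimal.
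\end{abstract}

\maketitle

{\small {\em Keywords:} Siegel disk, H\'enon map, small divisors, Brjuno function, plurisubharmonic functions, pointwise regularity, multifractal analysis.}

\section{Introduction}

Let $\al\in\R^d$, let $\Lambda$ be the diagonal matrix with entries $\la_j=e^{2i\pi\al_j}$, and let
\[ F_\al(z)=\Lambda z+O(z^2) \]
be holomorphic near $0\in\C^d$. We use the sup norm on $\R^d$ and $\C^d$, except for integer vectors, for which $|k|=\sum|k_j|$. The small divisors of order at most $n$ are measured by
\[
\Omega_n(\al)=\min\Big(1,\ \min_{\kappa\in\cK_n}|\la^\kappa-1|\Big),\qquad
\cK_n=\{k-e_j:\ k\in\N^d,\ 2\le|k|\le n,\ 1\le j\le d\}.
\]
If $\al$ is non-resonant, i.e. if no $\Omega_n(\al)$ vanishes, there is a unique formal series $\phi(z)=\sum\phi_kz^k=z+O(z^2)$ such that
\begin{equation}\label{conj}
F_\al\circ\phi=\phi\circ\Lambda .
\end{equation}
Let $r(\al)$ be the radius of the largest polydisc $\{|z|<r\}$ on which $\phi$ converges, with $r(\al)=0$ at resonant frequencies. For rational maps we allow $\phi$ to have a pole, so that $r(\al)$ is the conformal radius of the Siegel disk. We will study the function
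\[ L(\al)=-\log r(\al). \]

By Brjuno's theorem \cite{Br}, $L(\al)$ is finite if $\cB_1(\al)$ is finite, where
\[
\cB_n(\al)=\sum_{m=2n,4n,8n,\dots}\frac1m\log\frac{m}{\Omega_m(\al)} .
\]
The converse is due to Yoccoz for quadratic polynomials \cite{Yo}. It was recently obtained by Dudko, Luo and Zhang for all polynomials in one variable \cite{DLZ}, and by Geyer for rational maps \cite{Ge}. In one variable, the set where $L$ is finite is thus understood, and the next question is how $L$ varies.

The known answers concern the quadratic family $\la z+z^2$, and they compare $L$ with the Brjuno function $B$. Buff and Ch\'eritat proved that $L-B$ extends continuously \cite{BC}. Marmi, Moussa and Yoccoz conjectured that it is $1/2$-H\"older \cite{MMY}, and Cheraghi and Ch\'eritat proved this on the set of numbers of high type \cite{CC}, which has measure zero. Jaffard and Martin \cite{JM} showed that the $p$-exponent of $B$ is the inverse of the irrationality exponent, so that $B$ has the spectrum $2H$ on $[0,1/2]$.

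Such a comparison is not available in general: $L-B$ is already unbounded for $\la z+z^3$. For general one-dimensional families, semicontinuity properties of $r$ are given in \cite{ABC}, while the results on the smooth dependence of $\phi$ on $\al$, see \cite{CM}, hold on a small disk and do not reach the maximal radius. For $d\ge2$ there are lower bounds for $r$, see \cite{FMS}, but we know of no quantitative regularity result.

We will determine the multifractal spectrum of $L$ without using any arithmetic model. We consider two classes of families $(F_\al)_{\al\in U}$, with coefficients depending real-analytically on $\al$ in an open set $U\subset\R^d$.

\begin{itemize}
\item {\em Rational families}: $d=1$, and $F_\al$ is a rational map of degree $D\ge2$.
\item {\em Conservative families}: $d\ge2$, $F_\al$ is a polynomial map of degree at most $D$ whose Jacobian determinant does not depend on $z$, and the compact sets $Z$ such that $F_\al(Z)=Z$ lie in a fixed ball, locally uniformly in $\al$.
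\end{itemize}

The basic conservative examples are the {\em H\'enon families}. Let $g$ be any polynomial of degree $D\ge2$ with $g(0)=g'(0)=0$. Write $\prod_j(t-\la_j)=t^d-\sum_{i<d}c_it^i$, and let
\[
G_\al(x_0,\dots,x_{d-1})=\Big(x_1,\dots,x_{d-1},\ \sum_{i<d}c_ix_i+g(x_1)\Big).
\]
For $d=2$ these are the usual volume preserving H\'enon maps, parametrized by the eigenvalues of a fixed point. On the set $U$ where the $\la_j$ are distinct, we let $F_\al$ be $G_\al$ written in the eigenbasis $(1,\la_j,\dots,\la_j^{d-1})$. If $Z$ is compact and $G_\al(Z)=Z$, all coordinates take the same set of values on $Z$, and a value $x$ of largest modulus satisfies $|g(x)|\le2^d|x|$. This bounds $Z$, so the family is conservative.

Since $L$ is infinite on a dense set, its pointwise regularity has to be measured by local averages. For a ball $V\subset\R^d$, let
\[
\|f\|_{p,V}=\Big(\frac1{|V|}\int_V|f|^p\Big)^{1/p},\qquad
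\|f\|_{*,V}=\sup_{p\ge1}\frac{\|f\|_{p,V}}p .
\]
We write $V(\al,\rho)$ for the real ball of center $\al$ and radius $\rho$.

\begin{df}
Let $p\in[1,\infty)$ or $p=*$. The exponent $h^p_f(\al)$ is the supremum of the $H\in(0,1)$ such that, for some constant $c$,
\[ \|f-c\|_{p,V(\al,\rho)}=O(\rho^H)\qquad(\rho\to0). \]
It is $0$ if there is no such $H$.
\end{df}

{\bf Remarks:}
\begin{itemize}
\item For finite $p$, this is the exponent of Calder\'on and Zygmund \cite{CZ} used in \cite{JM}, truncated to $[0,1]$. Clearly $h^*_f\le h^p_f$.
\item The norm $\|\cdot\|_*$ is equivalent to that of the Orlicz space of exponentially integrable functions. Thus $h^*$ replaces the H\"older exponent ($p=\infty$) for functions with logarithmic singularities. See \cite{Ja} for exponents attached to general function spaces.
\end{itemize}

\begin{thm}\label{main}
Let $(F_\al)$ be a rational family or a H\'enon family. Then $h^*_L(\al)=1/(d+1)$ for almost every $\al$. For every nonempty open set $U'\subset U$,
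\[
\dim\{\al\in U':\ h^*_L(\al)=H\}=d-1+(d+1)H,\qquad 0\le H\le\frac1{d+1},
\]
where $\dim$ denotes the Hausdorff dimension.
\end{thm}

The main part of the proof is the following inequality, which involves no averaging.

\begin{thm}\label{reg}
Let $(F_\al)$ be a rational or conservative family, and let $0<H<1/(d+1)$. There is a set $E_H$ of dimension at most $d-1+(d+1)H$ with the following property. If $\al\in U\setminus E_H$, then $L(\al)$ is finite, and there is $C$ such that, for every large power of two $n$,
\begin{equation}\label{point}
-C\,\frac{\log n}n\le L(\beta)-L(\al)\le C\,\cB_n(\beta)
\end{equation}
whenever $|\beta-\al|\le n^{-1/H}$. Moreover, $h^p_L(\al)\ge h^*_L(\al)\ge H$ for all $p$.
\end{thm}

If $\beta$ stays in a Diophantine class, then $\cB_n(\beta)=O(n^{-1}\log n)$, and \eqref{point} is an ordinary H\"older estimate of exponent $H$, up to a logarithm. Let
\[ \tau(\al)=1+\limsup_{n\to\infty}\frac{\log(1/\Omega_n(\al))}{\log n}. \]
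For $d=1$, this is the irrationality exponent, with the value $+\infty$ at rationals.

\begin{cor}\label{rat}
For every rational family and every $\al\in U$,
\[ \frac1{\tau(\al)+A}\le h^*_L(\al)\le\frac1{\tau(\al)}, \]
where $A$ depends only on the degree. The spectrum of $L$ is $2H$ for $H\in[0,1/2]$, and $h^*_L$ takes no other value.
\end{cor}

{\bf Remark:} The spectrum found in \cite{JM} for $B$ is therefore shared by the Siegel disks of all rational families, and the exponent $1/2$ of \cite{MMY} becomes $1/(d+1)$ with $d$ frequencies. We do not prove the uniform estimate conjectured in \cite{MMY}. Also, for finite $p$ we obtain only the upper bound on the spectrum.

\smallskip

The idea is to approximate $L$, up to an error of about $n^{-1}\log n$, by a function $L_n$ of the first Taylor coefficients of $\phi$. For complex $\al$, this function is plurisubharmonic outside about $n^{d+1}$ resonant hyperplanes, most of which carry a pole of weight $O(1/n)$. The mass of its Laplacian, and hence its total variation, is then at most of order $n^d$, up to logarithms.

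Theorems \ref{main} and \ref{reg} are proved in Section \ref{s2}. Section \ref{s3} deals with Diophantine frequencies and completes the proof of Corollary \ref{rat}. Sobolev regularity and Lebesgue points are treated in Section \ref{s4}, and open questions are listed in Section \ref{s5}.

\section{Determination of the spectrum of $L$}\label{s2}

All statements are local in $\al$. We fix two small concentric closed cubes $K\subsetneq K'\subset U$, and $0<\eta\le1$ smaller than half the distance from $K$ to $\partial K'$. Let
\[ T_n=\{\al\in\C^d:\ \operatorname{Re}\al\in\operatorname{int}K',\ |\operatorname{Im}\al|<\eta/n\}. \]
We may assume that the coefficients of $F_\al$ are holomorphic near $\overline{T_1}$. The letters $C,c$ denote positive constants which may depend on these data. The letter $A$ denotes exponents which depend only on $d$ and $D$.

In the rational case, we follow a repelling periodic point analytically in $\al$, and send it to $\infty$ by a M\"obius map tangent to the identity at $0$. This does not change $r$. Now $\infty$ and the poles of $F_\al$ are in the Julia set, and $r$ is the radius of convergence of $\phi$. We write $F_\al=P/Q$ with $P,Q$ coprime and $Q(0)=1$. In the conservative case we let $P=F_\al$ and $Q=1$. In both cases, let
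\[
\psi=\frac1{Q(\phi)\det\phi'},\qquad
a_j=\max\Big(\max_{|k|=j}|\phi_k|,\ \max_{|k|=j-1}|\psi_k|\Big),
\]
where $\phi'$ is the Jacobian matrix. Note that $a_1=1$, and that $a_j$ depends only on the $j$-jet of $\phi$. Let $\nu=2D+1$.

\begin{lem}\label{apriori}
There is $M\ge1$ such that, if $\al\in K'$ and $r=r(\al)>0$, then
\[ a_j\le Mj^\nu r^{-j}\qquad\text{for all } j\ge1 . \]
\end{lem}

\begin{proof}
In the conservative case, $F_\al$ maps the compact set $\phi(\{|z|\le t\})$ onto itself for each $t<r$. Hence $|\phi|\le M$ and $|\phi_k|\le Mr^{-|k|}$. By \eqref{conj}, $\det\phi'$ is invariant under $\Lambda$. It is therefore constant, by non-resonance, and $\psi=1$.

In the rational case, $\phi$ is univalent on $|z|<r$ and omits the Julia set. This set contains a second repelling periodic point, which stays bounded for $\al\in K'$. By the Koebe $1/4$-theorem, $r\le C$, and every zero $w$ of $Q$ satisfies $|w|\ge r/4$. We apply the distortion theorems to $\phi$ and to the univalent function $\phi/(1-\phi/w)$. For $|z|=tr$, they give
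\[
|\phi|\le\frac r{(1-t)^2},\qquad \frac1{|\phi'|}\le\frac8{1-t},\qquad
\frac1{|1-\phi/w|}=\Big|1+\frac1w\,\frac\phi{1-\phi/w}\Big|\le\frac5{(1-t)^2}.
\]
Thus $|\psi|\le C(1-t)^{-\nu}$. We conclude by Cauchy's estimates with $t=1-1/(2j)$.
\end{proof}

\subsection{Pointwise irregularity of $L$}

We say that a hyperplane $R\subset\R^d$ (a point if $d=1$) is {\em singular of strength} $\gamma>0$ if each point of a dense subset of $R\cap U$ has a neighborhood on which
\[ L\ge\gamma\log\frac1{\dist(\cdot,R)}-O(1). \]

\begin{lem}\label{sing}
If an open ball $V\subset U$ meets a singular hyperplane of strength $\gamma$, then $\|L-c\|_{*,V}\ge\gamma/e$ for every $c\in\R$.
\end{lem}

\begin{proof}
For large $p$, we have $L-c\ge\gamma p-O(1)$ on a subset of $V$ whose measure is at least a constant times $e^{-p}$. Hence $\liminf_{p\to\infty}\|L-c\|_{p,V}/p\ge\gamma/e$.
\end{proof}

\begin{prp}\label{singrat}
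In a rational family, each irreducible fraction $p/q\in U$ is singular of strength $1/((2D-2)q)$.
\end{prp}

\begin{proof}
Write $F_{p/q}^{\circ q}(z)=z+az^{N+1}+\cdots$ with $a\ne0$. There are $N/q$ cycles of petals, and each attracts a critical point \cite[\S10]{Mi}. Hence $N\le(2D-2)q$.

Let $\al$ be close to $p/q$, with $r=r(\al)>0$. The function $f(z)=\phi(rz)/r$ belongs to the compact class of normalized univalent functions on the unit disk, and
\[ r^{-1}F_\al^{\circ q}(rz)=f(\la^qf^{-1}(z)). \]
On the right, the coefficient of $z^{N+1}$ is a polynomial in $\la^q$ and in finitely many coefficients of $f$, which vanishes when $\la^q=1$. Therefore $|a|r^N/2\le C_N|\la^q-1|$, and the result follows.
\end{proof}

For H\'enon maps there are no critical points to count, and we use a degeneration of the eigenvalues instead. Let $\cA$ be the set of $\kappa\in\N^d$ such that
\[ a=\kappa_1\quad\text{and}\quad b=\kappa_2+\dots+\kappa_d \]
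are positive and coprime, and $D-1$ divides $|\kappa|=a+b$.

\begin{prp}\label{singhen}
In a H\'enon family, each hyperplane $\{\kappa\cdot\al=p\}$ with $\kappa\in\cA$ and $p\in\Z$ is singular of strength $1/(|\kappa|+1)$.
\end{prp}

\begin{proof}
Let $x(z)=\sum x_kz^k=z_1+\dots+z_d+O(z^2)$ be the sum of the components of $\phi$. In the original coordinates, the linearizing map is $(x,x\circ\Lambda,\dots,x\circ\Lambda^{d-1})$, and \eqref{conj} becomes
\begin{equation}\label{rec}
\delta_k\,x_k=[g(x)]_k,\qquad \delta_k=\la^{-k}\prod_j(\la^k-\la_j),
\end{equation}
where $[\,\cdot\,]_k$ is the coefficient of $z^k$. Let $k^*=\kappa+e_1$ and $\Gamma=[g(x)]_{k^*}$. By Lemma \ref{apriori},
\begin{equation}\label{gam}
|\Gamma|\le C_\kappa\,|\la^\kappa-1|\,r^{-|\kappa|-1}.
\end{equation}

By \eqref{rec}, $\Gamma$ is a polynomial in the $1/\delta_k$ with $2\le|k|\le|\kappa|$. We claim that these $\delta_k$ and $\Gamma$ are all nonzero at some $\la\in(\C^*)^d$ with $\la^\kappa=1$. Since the entries of $\kappa$ are coprime, such a $\la$ comes from a point of the complex hyperplane $\kappa\cdot\al=p$. By analyticity, the same quantities are then nonzero on a dense open subset of the real hyperplane, and the proposition follows from \eqref{gam}.

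To prove the claim, take $\la_1=t^b$ and $\la_2=\dots=\la_d=t^{-a}$, with $t\to0$. Then $\la^k=t^{\ell(k)}$, where the {\em level} of $k$ is
\begin{equation}\label{level}
\ell(k)=bk_1-a(k_2+\dots+k_d)\equiv b|k|\pmod{a+b}.
\end{equation}
If $2\le|k|\le a+b$, this congruence shows that $\ell(k)\notin\{b,-a\}$. With $\varepsilon=(-t^a)^{d-1}$, we have
\[ \varepsilon\delta_k=(1-t^{b-\ell(k)})(1-t^{\ell(k)+a})^{d-1}. \]
So $\delta_k\neq0$ for small $t$. Moreover $1/(\varepsilon\delta_k)$ tends to $1$ if $-a<\ell(k)<b$, and to $0$ otherwise.

Write $g(x)=\sum g_ix^i$. Iterating \eqref{rec} expresses $\Gamma$ as a sum over planar rooted trees whose leaves carry labels among $e_1,\dots,e_d$, with sum $k^*$. An internal vertex with $i$ children contributes a factor $g_i$. If it is not the root, it also contributes $1/\delta_k$, where $k$ is the sum of the labels of the leaves that descend from it. There are $a+b+1$ leaves, so there are at least $v=(a+b)/(D-1)$ internal vertices, with equality exactly when all of them have $D$ children. Hence
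\[ \Gamma=\varepsilon^{v-1}\big(g_D^v\,N+o(1)\big), \]
where $N$ is the number of trees in which all internal vertices have $D$ children, and all those other than the root have their level in $(-a,b)$.

It remains to check that $N\ge1$. We build a word of length $a+b$ by the rule used for Christoffel words. Start with $e_1$. Append a letter from $\{e_2,\dots,e_d\}$ when the level of the word is positive, and $e_1$ when it is negative. By \eqref{level}, the level does not vanish before length $a+b$. All prefixes of length at least $2$ have their level in $(-a,b)$, so by \eqref{level} again the full word has level $0$. It therefore contains $e_1$ exactly $a$ times, and the other letters can be chosen so that its sum is $\kappa$. Append a last letter $e_1$. Now join the first $D$ letters to a vertex, then join this vertex and the next $D-1$ letters to a new vertex, and so on. The resulting tree is counted by $N$.
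\end{proof}

\subsection{Finite order approximations of $L$}

If $\al\in T_1$ and $\Omega_n(\al)>0$, the $n$-jet of $\phi$ is well defined and holomorphic in $\al$. Let
\[ L_n(\al)=\max_{1\le j\le n}\ \frac1j\log\frac{a_j}{Mj^\nu}. \]
This function is continuous and plurisubharmonic on $\{\Omega_n>0\}$. It is non-decreasing in $n$, and $L_1=-\log M$. By Lemma \ref{apriori} and the Cauchy--Hadamard formula,
\begin{equation}\label{limit}
L_n(\al)\nearrow L(\al)\qquad\text{for real non-resonant }\al .
\end{equation}

Subharmonicity with respect to the parameters, at a fixed frequency, is a classical tool in this subject, see \cite{PM}, and complex multipliers were used by Yoccoz \cite{Yo}. Another finite order radius, defined through orbits, appears in \cite{Ge}. The next lemma applies to jets the Newton step of R\"ussmann and Zehnder, see \cite{Ze}.

\begin{lem}\label{newton}
Let $\al\in T_n$ with $\Omega_n(\al)>0$, and let $X=Cn\,e^{L_n^+(\al)}$, where $C$ is large enough and $L_n^+=\max(L_n,0)$. Then $L_n$ is Lipschitz near $\al$, and its Lipschitz constant at $\al$ satisfies
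\begin{equation}\label{grad}
|\nabla L_n|\le X^A/\Omega_n .
\end{equation}
If moreover $\Omega_{2n}(\al)>0$, then
\begin{equation}\label{double}
L_{2n}-L_n\le\frac An\log\frac X{\Omega_{2n}} .
\end{equation}
\end{lem}

\begin{proof}
Let $r_n=e^{-L_n(\al)}\le M$. For a formal series $f$, let $\|f\|_N=\sum_{|k|\le N}|f_k|r_n^{|k|}$; for vectors and matrices we sum over the entries. These seminorms are submultiplicative. If $N\le2n$, composition with $\Lambda$ multiplies them by at most $e^{4\pi}$. Also $\|f'\|_{N-1}\le N\|f\|_N/r_n$.

By the definition of $L_n$, both $\|\phi\|_n$ and $\|\psi\|_{n-1}$ are at most $X^A$. Since $1/Q(\phi)=\psi\det\phi'$ and $(\phi')^{-1}=\psi\,Q(\phi)\operatorname{adj}\phi'$, it follows that
\begin{equation}\label{tame}
\|\phi'\|_{n-1}+\|(\phi')^{-1}\|_{n-1}+\|1/Q(\phi)\|_{n-1}\le X^A .
\end{equation}

We first consider the linearized equation. Let $(N_0,N)$ be $(2,n)$ or $(n+1,2n)$. Suppose that $\xi$ and $E$ have no term of degree less than $N_0$, and that
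\begin{equation}\label{lin}
\xi\circ\Lambda-F'(\phi)\,\xi=E\qquad\text{up to degree }N .
\end{equation}
By \eqref{conj}, $F'(\phi)\phi'=(\phi'\circ\Lambda)\Lambda$. Hence $W=(\phi')^{-1}\xi$ satisfies
\[ W\circ\Lambda-\Lambda W=(\phi'\circ\Lambda)^{-1}E\qquad\text{up to degree }N. \]
Only terms of degree at most $N-N_0\le n-1$ of $(\phi')^{\pm1}$ are involved here. The coefficients of $W$ are obtained through division by the numbers $\la^k-\la_j$, which have modulus at least $c\,\Omega_N$. So \eqref{tame} yields
\begin{equation}\label{solve}
\|\xi\|_N\le X^A\|E\|_N/\Omega_N .
\end{equation}

Let us prove \eqref{grad}, for $n\ge2$. A dot denotes a partial derivative in $\al$. Differentiating \eqref{conj}, we see that $\xi=\dot\phi$ satisfies \eqref{lin} with $(N_0,N)=(2,n)$ and
\[ E=\dot F(\phi)-(\phi'\circ\Lambda)\dot\Lambda z,\qquad \dot F=(\dot PQ-P\dot Q)/Q^2 . \]
The numerator of $\dot F$ has no constant term, so \eqref{tame} gives $\|E\|_n\le X^A$. Thus $\|\dot\phi\|_n\le X^A/\Omega_n$. Let $J=Q(\phi)\det\phi'$. Then $\dot\psi=-\psi^2\dot J$, and $\dot J$ is affine in $(\dot\phi,\dot\phi')$. Hence $\|\dot\psi\|_{n-1}\le X^A/\Omega_n$ as well. Near $\al$, $L_n$ is the maximum of finitely many smooth functions $j^{-1}\log(|y|/Mj^\nu)$, where $y$ is a coefficient of $\phi$ or $\psi$ such that $|y(\al)|r_n^j=Mj^\nu\ge1$. For each of them, $|\dot y/y|\le X^A/\Omega_n$ at $\al$. This proves \eqref{grad}.

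We turn to \eqref{double}. If $J$ is any scalar series with $J(0)=1$, and $S$ is the $(n-1)$-jet of $1/J$, then
\begin{equation}\label{inv}
1/J=S(2-JS)\qquad\text{up to degree }2n-1 .
\end{equation}
Let $\chi$ be the $n$-jet of $\phi$, and let $\xi=\phi-\chi$. Terms quadratic in $\xi$ have degree larger than $2n$. So \eqref{lin} holds with $(N_0,N)=(n+1,2n)$ and $E=F(\chi)-\chi\circ\Lambda$. By \eqref{tame} and \eqref{inv} with $J=Q(\chi)$, we have $\|1/Q(\chi)\|_{2n-1}\le X^A$. Since $P(\chi)$ has no constant term, $\|E\|_{2n}\le X^A$. Now \eqref{solve} gives $\|\phi\|_{2n}\le X^A/\Omega_{2n}$. Using \eqref{inv} with $J=Q(\phi)\det\phi'$, we get $\|\psi\|_{2n-1}\le(X/\Omega_{2n})^A$. Therefore $a_jr_n^j\le(X/\Omega_{2n})^A$ for $n<j\le2n$, which implies \eqref{double}.
\end{proof}

{\em From now on, $m$ and $n$ are powers of two.} Let $\theta_m=\log(m/\Omega_m)$. This sequence is non-decreasing, and $\theta_2\ge\log2$. On $T_n$, \eqref{double} gives
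\[ L_{2m}^+\le(1+A/m)L_m^++C\theta_{2m}/m\qquad(m\le n). \]
The product of the $1+A/m$ converges and $L_1^+=0$. Hence, on $T_n$,
\begin{equation}\label{size}
L_n^+\le C_1\sum_{2\le m\le n}\frac{\theta_m}m\le C_1\theta_n .
\end{equation}
Inserting this bound in \eqref{double}, and then using \eqref{limit}, we obtain for real $\al$ with $\Omega_n(\al)>0$
\begin{equation}\label{approx}
0\le L_{2n}-L_n\le C\theta_{2n}/n,\qquad\qquad 0\le L-L_n\le C\cB_n .
\end{equation}

\begin{lem}\label{tail}
If $V$ is a ball of radius $\rho\le1/2$ and $m\ge2$, then
\[ \|\theta_m\|_{*,V}\le C\log(m/\rho),\qquad \|\cB_n\|_{*,V}\le\frac Cn\log(2n/\rho). \]
\end{lem}

\begin{proof}
The integral of $|\la^\kappa-1|^{-1/2}$ over a unit cube is finite, and is the same for all integer vectors $\kappa\ne0$. Since $\#\cK_m\le Cm^d$, the mean of $e^{\theta_m/2}$ on $V$ is at most $Y=Cm^{d+1}\rho^{-d}$. Applying the inequality $(x^+)^p\le p^pe^x$ to $x=\theta_m/2-\log Y$, we get $\|\theta_m\|_{p,V}\le2\log Y+2p$. This gives the first bound, and the second follows by summation.
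\end{proof}

\subsection{Pointwise regularity of $L$}

The pointwise bound \eqref{grad} loses a large power of $n$. On average, only $n^d$ is lost, up to logarithms.

\begin{prp}\label{key}
If $h\in\C^d$ and $|h|\le t\le\eta/(16n)$, then
\[ \int_K|L_n(x+h)-L_n(x)|\,dx\le C\,n^d\,t\log^2(1/t). \]
\end{prp}

\begin{proof}
We first write $L_n$ as a difference of plurisubharmonic functions on the whole tube $T_n$. On this tube, for $\kappa\in\cK_n$,
\begin{equation}\label{div}
\tfrac12\,|e^{2i\pi\kappa\cdot\operatorname{Re}\al}-1|\le|\la^\kappa-1|\le C_0:=1+e^{4\pi}.
\end{equation}
The function
\[ w_n=C_1\sum_{2\le m\le n}\frac1m\sum_{\kappa\in\cK_m}\log\frac{|\la^\kappa-1|}{C_0} \]
is plurisubharmonic and nonpositive on $T_n$, and each inner sum is at most $\log\Omega_m$. By \eqref{size}, $L_n+w_n\le C_2$, where $C_2=C_1\sum_m m^{-1}\log m$. So $v_n=L_n+w_n-C_2$ is nonpositive, and it is plurisubharmonic outside an analytic hypersurface. It therefore extends to a plurisubharmonic function on $T_n$. Since $L_n\ge-\log M$, we have $|v_n|\le|w_n|+C$. By \eqref{div}, for every real $y$ with $|y|<\eta/n$,
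\begin{equation}\label{mass}
\int_{K'}(|v_n|+|w_n|)(x+iy)\,dx\le C\sum_{m\le n}m^{d-1}\le Cn^{d-1}\log(2n)=:Y .
\end{equation}
As $L_n=v_n-w_n+C_2$, it is enough to prove that, for $v=v_n$ and $v=w_n$,
\begin{equation}\label{goal}
\int_K|v(x+h)-v(x)|\,dx\le CYnt\log(1/t).
\end{equation}

We use the following fact in one variable. If $u\not\equiv-\infty$ is subharmonic on the unit disk $\mathbb D$, $\sigma\in\C$ and $|\sigma|\le s\le1/16$, then
\begin{equation}\label{one}
\int_{-1/8}^{1/8}|u(x+\sigma)-u(x)|\,dx\le Cs\log(1/s)\iint_{\mathbb D}|u| .
\end{equation}
Indeed, on $|z|<1/2$, the Riesz decomposition writes $u$ as the sum of a potential $\int_{|\zeta|<1/2}\log|z-\zeta|\,d\mu(\zeta)$ and a harmonic function $u_0$. Testing $\Delta u$ against a cutoff function shows that the mass of this potential is at most $C\iint|u|$. The same bound then holds for the $L^1$ norm of $u_0$, and hence for its gradient on $|z|\le1/4$. Finally,
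\[
\big|\log|x+\sigma-\zeta|-\log|x-\zeta|\big|\le\log\Big(1+\frac s{|x-\zeta|}\Big)+\log\Big(1+\frac s{|x+\sigma-\zeta|}\Big),
\]
and the integral of the right-hand side over $|x|\le1/8$ is $O(s\log(1/s))$, uniformly in $\zeta$. This proves \eqref{one}.

Now pass from $x$ to $x+h$ by changing one coordinate at a time. At each step, fix the other coordinates, and let $u$ be the restriction of $v$ to the remaining one. With $\varepsilon=\eta/n$, \eqref{one} gives after rescaling
\[
\int_{|x-x_0|<\varepsilon/8}|u(x+h_j)-u(x)|\,dx\le\frac{Ct\log(1/t)}{\varepsilon^2}\iint_{|z-x_0|<\varepsilon}|u| .
\]
We sum over real centers $x_0$ spaced by $\varepsilon/4$, and integrate over the real parts of the other coordinates. The disks have bounded overlap, so by \eqref{mass} the double integrals add up to at most $C\varepsilon Y$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
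In this proof the constants may depend on $H$. Let $n$ be large and $\rho=n^{-1/H}$, so that $20\rho\le\eta/(16n)$. Let $\Pi(x,t)$ be the closed complex polydisc of center $x$ and radius $t$. For $x\in K$, let $\omega(x)$ be the mean of $|L_n-L_n(x)|$ on $\Pi(x,20\rho)$. By Proposition \ref{key},
\[ \int_K\omega\le Cn^d\rho\log^2n . \]

Cut $K$ into equal cubes with side between $\rho/2$ and $\rho$. We call such a cube {\em bad} if $\omega>1/n$ almost everywhere on it, or if $\Omega_n<\rho$ at some complex point within distance $20\rho$ of it. The cubes of the first kind have total volume at most $Cn^{d+1}\rho\log^2n$. By \eqref{div}, a cube of the second kind lies in $\{x\in K:\dist(\kappa\cdot x,\Z)\le Cn\rho\}$ for some $\kappa\in\cK_n$. These sets have total volume at most $Cn^{d+1}\rho$. So the number of bad cubes is at most
\[ Cn^{d+1}\rho^{1-d}\log^2n=C\rho^{-(d-1)-(d+1)H}\log^2n . \]
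Let $E_H$ be the set of points which lie in a bad cube for infinitely many $n$. Since $\rho$ runs through a geometric sequence, $\dim E_H\le d-1+(d+1)H$.

Let $\al\in\operatorname{int}K\setminus E_H$. For all large $n$, there is $x$ such that $|x-\al|\le\rho$, $\omega(x)\le1/n$, and $\Omega_n\ge\rho$ on $\Pi(x,20\rho)$. In particular $\Omega_n(\al)\ge n^{-1/H}$ for all large $n$, whence
\begin{equation}\label{tailal}
\cB_n(\al)\le Cn^{-1}\log n .
\end{equation}

The function $L_n$ is plurisubharmonic near $\Pi(x,20\rho)$. By the mean value inequality,
\[ L_n\le L_n(x)+4^d/n\qquad\text{on }\Pi(x,10\rho). \]
For a lower bound, let $\beta\in\Pi(x,2\rho)$, and let $S(t)$ be the maximum of $L_n-L_n(x)$ on $\Pi(\beta,t)$. This is a convex function of $\log t$, with $S(2\rho)\ge0$ and $S(4\rho)\le4^d/n$. Therefore
\[ S(t)\ge-\frac Cn\log\frac{2\rho}t\qquad(0<t\le2\rho). \]
By \eqref{grad} and \eqref{size}, $L_n$ has Lipschitz constant at most $n^{C_3}$ on $\Pi(x,20\rho)$, for some $C_3\ge1/H$. We choose $t=n^{-C_3-1}$, and get $L_n(\beta)-L_n(x)\ge S(t)-1/n$. Altogether, $|L_n-L_n(x)|\le Cn^{-1}\log n$ on $\Pi(x,2\rho)$. Hence
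\[ |L_n(\beta)-L_n(\al)|\le Cn^{-1}\log n\qquad\text{if }|\beta-\al|\le\rho . \]

Together with \eqref{approx}, \eqref{tailal} and the trivial bound $\cB_n\ge(2n)^{-1}\log n$, this yields \eqref{point}. By Lemma \ref{tail},
\[ \|L-L(\al)\|_{*,V(\al,\rho)}\le C\rho^H\log(1/\rho). \]
Consecutive values of $\rho$ have a fixed ratio, so this holds for all small radii. Thus $h^*_L(\al)\ge H$. Finally, we cover $U$ by the interiors of countably many cubes $K$.
\end{proof}

To prove Theorem \ref{main}, we need the mass transference principle of Beresnevich and Velani, in the following special case of \cite[Theorem 1]{AB}.

\begin{prp}\label{mtp}
Let $(R_i)$ be a sequence of hyperplanes of $\R^d$, let $\rho_i\to0$, and let $0<\sigma\le1$. Assume that almost every point $\al$ of a ball $V$ satisfies $\dist(\al,R_i)<\rho_i^\sigma$ for infinitely many $i$. Then the set of $\al\in V$ which satisfy $\dist(\al,R_i)<\rho_i$ for infinitely many $i$ has positive $(d-1+\sigma)$-dimensional Hausdorff measure.
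\end{prp}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a ball $V\subset U'$. Enumerate the hyperplanes $R_i$ given by Proposition \ref{singrat} or \ref{singhen} which pass within distance $1$ of $V$, and let $q_i$ be the corresponding $q$ or $|\kappa|$. Then $q_i\to\infty$, and $R_i$ has strength at least $c/q_i$. For $H>0$, let
\[ W_H=\{\al\in V:\ \dist(\al,R_i)<q_i^{-1/H}\text{ for infinitely many }i\}. \]
Lemma \ref{sing}, applied to the balls $V(\al,q_i^{-1/H})$, shows that
\begin{equation}\label{WH}
h^*_L\le H\quad\text{on }W_H .
\end{equation}

Let us check that $W_{1/(d+1)}$ has full measure in $V$. For $d=1$ this is Dirichlet's theorem. For $d\ge2$, consider on $\R^d/\Z^d$ the events
\[ \dist(\kappa\cdot\al,\Z)<|\kappa|^{-d},\qquad\kappa\in\cA . \]
Such an event means that $\al$ is within distance $|\kappa|^{-d-1}$ of a hyperplane $\kappa\cdot\al=p$, and its probability is $2|\kappa|^{-d}$. These events are pairwise independent, because two distinct elements of $\cA$ are never proportional. If $N\ge2$ is a multiple of $D-1$, at least $cN^{d-2}\varphi(N)$ elements of $\cA$ satisfy $|\kappa|=N$, where $\varphi$ is Euler's function. Since $\varphi((D-1)j)\ge\varphi(j)$ and $\sum\varphi(j)/j^2=\infty$, the sum of the probabilities diverges. We conclude by the Borel--Cantelli lemma for pairwise independent events.

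We now separate the level sets as in \cite{JM}. Let $s(H)=d-1+(d+1)H$. If $H<H'<1/(d+1)$, then $\{h_L^*\le H\}\subset E_{H'}$. Hence
\[ \dim\{h^*_L\le H\}\le s(H)\qquad\text{for }0\le H\le1/(d+1). \]
If $H>0$, the set $\{h^*_L<H\}$ is therefore a countable union of sets of dimension less than $s(H)$, and its $s(H)$-dimensional measure is zero. By Proposition \ref{mtp} with $\rho_i=q_i^{-1/H}$ and $\sigma=(d+1)H$, the $s(H)$-dimensional measure of $W_H$ is positive. With \eqref{WH}, this shows that $\{\al\in V:h_L^*(\al)=H\}$ has dimension $s(H)$. For $H=1/(d+1)$, it shows that this set has full measure. For $H=0$, we note that $h^*_L$ vanishes on each $R_i\cap V$, by Lemma \ref{sing}.
\end{proof}

\section{Diophantine frequencies}\label{s3}

Theorem \ref{reg} has an exceptional set. With a smaller exponent, the same inequality holds at every Diophantine frequency, and uniformly. For $\gamma>0$ and $\tau\ge1$, let $DC(\gamma,\tau)$ be the set of $\al$ such that $\Omega_n(\al)\ge\gamma n^{1-\tau}$ for all $n$.

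\begin{prp}\label{dioph}
Let $(F_\al)$ be a rational or conservative family. There are $c,C>0$ such that \eqref{point} holds for all $\al\in K\cap DC(\gamma,\tau)$, all $n\ge2$, and all $\beta$ with $|\beta-\al|\le cn^{-\tau-A}$. Consequently $L$ is H\"older continuous on $K\cap DC(\gamma,\tau)$, with any exponent less than $1/(\tau+A)$, and
\[ h^*_L(\al)\ge\frac1{\tau(\al)+A}\qquad\text{for all }\al\in U . \]
\end{prp}

\begin{proof}
If $\kappa\in\cK_n$, then $\la^\kappa$ varies by at most $4\pi n|\beta-\al|$ on the segment $[\al,\beta]$. So, if $c$ is small, $\Omega_m\ge\frac12\gamma m^{1-\tau}$ on this segment for all $m\le n$. By \eqref{size}, $L_n^+$ is bounded there independently of $n$. Then \eqref{grad} gives
\[ |L_n(\beta)-L_n(\al)|\le Cn^{A+\tau-1}|\beta-\al|\le C/n . \]
Since $\cB_n\le Cn^{-1}\log n$ on $DC(\gamma,\tau)$, both \eqref{point} and the H\"older continuity follow from \eqref{approx}. The last assertion follows from Lemma \ref{tail}, on letting $\tau$ decrease to $\tau(\al)$.
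\end{proof}

This gives the lower bound in Corollary \ref{rat}. The upper bound follows from Proposition \ref{singrat} and Lemma \ref{sing}. Indeed, if $\tau<\tau(\al)$, then $V(\al,q^{-\tau})$ contains a fraction with denominator at most $q$, for arbitrarily large $q$. As $\tau(\al)\ge2$, the exponent never exceeds $1/2$, and the spectrum is given by Theorem \ref{main}.

\section{Additional regularity results}\label{s4}

In this section, $(F_\al)$ is any rational or conservative family.

\subsection{Sobolev regularity of $L$}

\begin{prp}
If $1\le p<\infty$ and $0<s<\min\big(\frac1p,\frac1{d+1}\big)$, then $L\in W^{s,p}_{loc}(U)$.
\end{prp}

\begin{proof}
Write $L=L_1+\sum f_n$, where $f_n=L_{2n}-L_n$. By \eqref{approx} and Lemma \ref{tail},
\[ \|f_n\|_{L^q(K')}\le C_q\,n^{-1}\log(2n)\qquad\text{for all }q<\infty . \]
Let $h\in\R^d$, with $t=|h|$ small, and let $\Delta_hf=f(\cdot+h)-f$. The terms with $n>t^{-1/(d+1)}$ contribute $O(t^{1/(d+1)}\log(1/t))$ to $\|\Delta_hL\|_{L^p(K)}$.

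For the other terms, choose $\sigma$ such that $s<\sigma<\min(1/p,1/(d+1))$, and define $q$ by $1/p=\sigma+(1-\sigma)/q$. By Proposition \ref{key} and H\"older's inequality,
\[
\|\Delta_hf_n\|_{L^p(K)}\le C(n^dt)^\sigma n^{\sigma-1}\log^2(1/t)=Ct^\sigma n^{(d+1)\sigma-1}\log^2(1/t).
\]
Summing over $n$, we get $\|\Delta_hL\|_{L^p(K)}\le Ct^\sigma\log^2(1/t)$, which implies the result.
\end{proof}

For rational and H\'enon families, and for $p\ge d+1$, the threshold $1/p$ is optimal. Indeed, a function in $W^{s,p}$ with $s>1/p$ is essentially bounded on almost every segment in a given direction, and this fails across a singular hyperplane.

\subsection{Lebesgue points of $L$}

Balazard and Martin proved that Brjuno numbers are Lebesgue points of $B$ \cite{BM}. The same is true for $L$, in every dimension.

\begin{prp}
If $\cB_1(\al)<\infty$, then $\|L-L(\al)\|_{*,V(\al,\rho)}\to0$ as $\rho\to0$.
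\end{prp}

\begin{proof}
Let $V=V(\al,\rho)$ and $m\ge2$. If $\rho\le\Omega_m(\al)/(8\pi m)$, then $\Omega_m\ge\Omega_m(\al)/2$ on $V$. Otherwise we apply Lemma \ref{tail}. In both cases $\|\theta_m\|_{*,V}\le C\theta_m(\al)$, so that $\|\cB_n\|_{*,V}\le C\cB_n(\al)$. Since $L_n$ is continuous at $\al$, \eqref{approx} gives
\[ \limsup_{\rho\to0}\|L-L(\al)\|_{*,V}\le C\cB_n(\al), \]
and we let $n\to\infty$.
\end{proof}

\section{Concluding remarks}\label{s5}

For the Brjuno function, all the finite $p$-exponents equal $1/\tau(\al)$ \cite{JM}. We do not know whether $h_L^p=h^*_L=1/\tau$ at every point for every rational family. To extend Theorem \ref{main} to finite $p$, one would need to know that the singularities of Propositions \ref{singrat} and \ref{singhen} are already visible at a distance comparable to the spacing of the resonances.

For $d\ge2$, Theorem \ref{main} describes the spectrum from $H=0$ up to the almost sure exponent. The resonant vectors $\kappa$ lie essentially in the positive cone, so that Dirichlet's theorem does not apply to them. Exponents larger than $1/(d+1)$ may therefore occur on a null set, and we have not determined them.

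Finally, our regularity results use the global dynamics only through Lemma \ref{apriori}. They hold for any analytic family $P/Q$ in which $\phi$ and $\psi$ satisfy such polynomial bounds. It would be interesting to know whether this is the case for the holomorphic endomorphisms of $\mathbb P^d$.

\end{document}
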